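\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Sp}{\mathbb{S}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\la}{\lambda}\newcommand{\om}{\omega}
\newtheorem{main}{Theorem}\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{The Lawson problem in Berger spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sp^3_\tau$ be the Berger sphere obtained from the round sphere by shrinking the Hopf fibres by a factor $\tau<1$. We prove that for $\tau\ge1/\sqrt3$ it contains exactly two embedded minimal tori up to isometry, and that this threshold is sharp. For every $\tau<1$ and every value of the mean curvature, we prove that mean-convex Alexandrov embedded constant mean curvature tori have spectral genus at most two. The proof uses a Sym--Bobenko formula with one Sym point off the unit circle, a compactness theorem for Alexandrov embedded cylinders, and a deformation of spectral data which increases the flux.
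\end{abstract}
\maketitle

\section*{Introduction}

Brendle \cite{Bre} proved Lawson's conjecture that the Clifford torus is the only embedded minimal torus in the round $\Sp^3$. Andrews and Li \cite{AL} showed that embedded constant mean curvature ({\sc cmc}) tori in $\Sp^3$ are rotational. Hauswirth, Kilian and Schmidt developed a spectral theory of minimal annuli in $\Sp^2\times\R$ \cite{HKS1}. They used it to classify the properly embedded ones \cite{HKS2}, and to treat Alexandrov embedded {\sc cmc} cylinders in $\Sp^3$ \cite{HKS3}.

The Berger spheres $\Sp^3_\tau$, $0<\tau<1$, interpolate between these two geometries. Each of them contains the two non-congruent embedded minimal tori
\[
\mathcal C=\{|z_1|=|z_2|\},\qquad \mathcal H=\{\Im(z_1z_2)=0\},
\]
see \cite{Tor2,CMT}. Torralbo \cite{Tor1} found numerically a further rotational one for $\tau=0.4$. He conjectured that such tori exist precisely below a threshold $\tau_0\approx0.57$. To our knowledge, no classification of embedded minimal tori in a non-round Berger sphere has been given. Our main results are the following.

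\begin{main}\label{A}
\begin{enumerate}
\item If $1/3\le\tau^2<1$, every embedded minimal torus in $\Sp^3_\tau$ is congruent to $\mathcal C$ or to $\mathcal H$.
\item If $\tau^2<1/3$, there are up to congruence exactly three embedded minimal tori with a continuous symmetry: $\mathcal C$, $\mathcal H$ and one more rotational torus. Every other embedded minimal torus has spectral genus two.
\end{enumerate}
\end{main}

We call a {\sc cmc} torus \emph{Alexandrov embedded} if it is the boundary of an immersed compact $3$-manifold and its mean curvature vector vanishes or points inwards. This includes all embedded {\sc cmc} tori.

\begin{main}\label{B}
Let $0<\tau<1$. Every Alexandrov embedded {\sc cmc} torus in $\Sp^3_\tau$ has a nonsingular spectral curve of genus at most two.
\end{main}

The bound is attained (Remark \ref{sharp}), and Theorem \ref{classification} identifies the relevant component of the space of spectral data. We do not count the minimal tori of spectral genus two, and we do not treat $\tau>1$.

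The strategy of maximizing a flux over embedded cylinders is due to \cite{HKS2}. The local form of the Whitham deformation and the gluing of Alexandrov embeddings are modelled on \cite{HKS2,HKS3,HKS4}. In $\Sp^2\times\R$ the maximum exists by a curvature estimate of Meeks and Rosenberg. That estimate is not available here, and we replace it by a two-point estimate in the spirit of Frankel \cite{Fra} and Brendle \cite{Bre}. The immersion formula was suggested by Klim\v c\'\i k's relation between the Yang--Baxter and principal chiral models \cite{Kli}, and by the $\mu$-Darboux transforms of \cite{CLP}.

In the first section we prove the immersion formula, and in the second we introduce spectral data. The third section shows that Alexandrov embeddedness survives deformations, and the fourth contains the compactness theorem. In the fifth section we deform spectral data and prove Theorem \ref{B}. The sixth section locates the branch points of the spectral curve in the minimal case. In the last section we compare the two sides of an embedded minimal torus and prove Theorem \ref{A}.

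\section{Constant mean curvature surfaces in Berger spheres}

For $0<\tau\le1$, the Berger sphere $\Sp^3_\tau$ is the unit sphere of $\C^2$ with the metric
\[
|\det(X,dX)|^2+\tau^2\eta^2,\qquad \eta=\Im\langle dX,X\rangle .
\]
Its sectional curvatures are at least $\tau^2$. The group $\mathrm U(2)$ and complex conjugation act by isometries. Consider an oriented surface with unit normal $n$ and mean curvature $H$, and let $n_3$ be the component of $n$ along the fibres. For a suitable orientation of $\Sp^3$,
\begin{equation}\label{eta}
d\eta=-2n_3\,dA,\qquad \tau\,d{*\eta}=2Hn_3\,dA .
\end{equation}
A {\sc cmc} torus with $n_3\equiv0$ covers a \textbf{Hopf torus} $\{|z_1|=\mathrm{const}\}$, up to congruence.

We parameterize $(\tau,H)\in(0,1]\times[0,\infty)$ bijectively by $w=re^{i\vartheta}$, with $0<r\le1$ and $0<\vartheta\le\pi/2$, through
\[
\tau=\frac{2\sin\vartheta}{|w-w^{-1}|},\qquad H=\tau\cot\vartheta .
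\]
The round sphere corresponds to $r=1$. Put
\[
\la_0=w^2,\quad \kappa=\tfrac i4(w-w^{-1}),\quad p=\kappa/w,\quad q=-\kappa w,\quad 1+ic=\bar\kappa/\Re\kappa .
\]

\subsection*{Sym--Bobenko type formula.}
Let $\om$ be a real solution of the sinh-Gordon equation $8\om_{z\bar z}+\sinh2\om=0$, and let $|\gamma|=1$. As in \cite{HKS1}, the \textbf{extended frame} is the solution of $F_\la^{-1}dF_\la=\alpha_\la$, $F_\la(0)=1$, where
\[
\alpha_\la=\frac14\begin{pmatrix}2\om_z&i\la^{-1}e^\om\\ i\gamma e^{-\om}&-2\om_z\end{pmatrix}dz
+\frac14\begin{pmatrix}-2\om_{\bar z}&i\bar\gamma e^{-\om}\\ i\la e^{\om}&2\om_{\bar z}\end{pmatrix}d\bar z .
\]

\begin{theorem}\label{sym}
For $\psi_0\in\C^2\setminus\{0\}$, the map
\begin{equation}\label{X}
X=|\phi|^{-1+ic}\,\phi,\qquad \phi=F_1F_{\la_0}^{-1}\psi_0,
\end{equation}
is a conformal immersion $\C\to\Sp^3_\tau$ of mean curvature $H$.

Conversely, let $\tau<1$ and let $X:\C/\Gamma\to\Sp^3_\tau$ be a conformal immersion of mean curvature $H$ with $n_3\not\equiv0$. After scaling $z$ and applying an isometry, $X$ has the form \eqref{X}. Here $\om$ is $\Gamma$-periodic, and $F_1(T)=\pm1$ for $T\in\Gamma$.
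\end{theorem}

\begin{proof}
We have
\begin{equation}\label{dphi}
d\phi=F_1(\alpha_1-\alpha_{\la_0})F_1^{-1}\phi,\qquad
\alpha_1-\alpha_{\la_0}=e^\om\begin{pmatrix}0&p\,dz\\ q\,d\bar z&0\end{pmatrix}.
\end{equation}
Put $\chi=e^{\om/2}F_1^{-1}X$ and $\Theta=p\bar\chi_1\chi_2\,dz+q\chi_1\bar\chi_2\,d\bar z$. Then $d\log|\phi|=\Re\Theta$ and $\eta=\Im((1+ic)\Theta)$. Inserting the constants gives
\begin{gather}
\det(X,X_z)=-p\chi_2^2,\quad \det(X,X_{\bar z})=q\chi_1^2,\quad
\tau\eta(\partial_z)=i|\kappa|e^{-i\vartheta}\bar\chi_1\chi_2,\label{spin}\\
\Re\Theta=\frac{\tau(r^2-r^{-2})}{8|\kappa|}\,(\cos\vartheta\,\eta+\sin\vartheta\,{*\eta}).\label{fluxform}
\end{gather}
Since $-p\bar q=|\kappa|^2e^{-2i\vartheta}$, the map $X$ is conformal, with
\begin{equation}\label{metric}
ds=|\kappa|\,(r|\chi_1|^2+r^{-1}|\chi_2|^2)\,|dz| .
\end{equation}
Moreover $n_3=0$ exactly where $|p||\chi_2|^2=|q||\chi_1|^2$. The form \eqref{fluxform} is closed. So by \eqref{eta} the mean curvature is $\tau\cot\vartheta$ whenever $r<1$ and $n_3\ne0$. The general case follows by continuity in $r$ and $\psi_0$.

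For the converse, conformality says that \eqref{spin} has a nowhere vanishing solution $\chi$, unique up to sign. Define $\om$ and $F_1\in\mathrm{SU}_2$ by $\chi=e^{\om/2}F_1^{-1}X$. By \eqref{eta} and \eqref{fluxform} we can write $\Re\Theta=d\varrho$. Then $\phi=e^{(1-ic)\varrho}X$ satisfies \eqref{dphi}, with the explicit matrix given there.

Write the first row of $F_1^{-1}(F_1)_z$ as $(\frac12(\om_z-u),\,\frac i4e^\om+v)$, and put $E=p\bar v-qv$. The integrability condition of \eqref{dphi} is
\[
E\chi_1+p\bar u\chi_2=0,\qquad qu\chi_1+E\chi_2=0 .
\]
Thus $p\bar u\chi_2^2=qu\chi_1^2$. So $u=0$ on the set $\{n_3\neq0\}$, which is dense by analyticity. Then $E=0$, and $v=0$ because $|p|\ne|q|$.

Hence $F_1^{-1}dF_1=\alpha_1$ for some periodic function $\gamma$. The Maurer--Cartan equation says that $\gamma$ is holomorphic and that $16\om_{z\bar z}+e^{2\om}-|\gamma|^2e^{-2\om}=0$. So $\gamma$ is constant, and integration over the torus shows $\gamma\ne0$. We scale $z$ so that $|\gamma|=1$. By \eqref{dphi}, $F_1^{-1}\phi$ is parallel for $d+\alpha_{\la_0}$, which is \eqref{X}.
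\end{proof}

By \eqref{spin}, the tangent plane, read in a left-invariant frame, is a fixed smooth function of $[\bar\chi_1:\chi_2]$. The diagonal part of $\alpha_{\la_0}$ does not move this point. Hence
\begin{equation}\label{est}
C^{-1}e^\om|dz|\le ds\le Ce^\om|dz|,\qquad |\mathrm{II}|\le C(1+e^{-2\om}),\qquad |d\log|\phi||\le C\,ds .
\end{equation}
Here and below, constants are uniform for $w$ in a compact set.

\section{Spectral data}

A \textbf{potential} of degree $g$ is a Laurent polynomial $\xi=\sum_{d=-1}^g\hat\xi_d\la^d$ in $\mathfrak{sl}_2(\C)$ with three properties: $\la^{(1-g)/2}\xi\in\mathfrak{su}_2$ on $\Sp^1$; $\hat\xi_{-1}\in\bigl(\begin{smallmatrix}0&i\R^+\\0&0\end{smallmatrix}\bigr)$; and the polynomial $a=-\la\det\xi$ has $|a(0)|=\frac1{16}$. The \textbf{isospectral set} $I(a)$ consists of all potentials with the given $a$. The \textbf{spectral curve} is $\nu^2=a(\la)/\la$. We call a polynomial $P$ \emph{real} if $\la^{-\deg P/2}P$ is real on $\Sp^1$ and $|P(0)|=1$. We use the following known facts.

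\begin{enumerate}
\item[(P1)] The unitary Iwasawa factor of $\exp(z\xi)$ is an extended frame. The polynomial Killing field $F_\la^{-1}\xi F_\la$ takes values in $I(a)$, and the nonzero entry of its residue is $\frac i4e^{\om}$. In this way translations of $z$ act on $I(a)$ \cite[Section 3]{HKS1}.
\item[(P2)] Every doubly periodic $\om$ arises in this way \cite{PS,Hit}. Up to a rotation of $z$ and a constant diagonal gauge, multiplying $\xi$ by a real polynomial does not change the frame, and each frame has a unique potential without zeros in $\C^\times$ \cite[Propositions 4.4, 4.5]{HKS1}. Its degree is the \textbf{spectral genus}. This is at most one if $\om$ depends on only one linear coordinate \cite[Section 7]{HKS1}.
\item[(P3)] The map $\xi\mapsto a$ is open and proper \cite[Lemma 3.4]{HKS3}. If $a$ has simple roots, then $I(a)\cong(\Sp^1)^g$, and for $g=1$ this is one orbit of the translations \cite[Theorem 4.8, Proposition 4.12]{HKS1}. Consequently $I(a)$ is always compact and connected, and it depends continuously on $a$.
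\item[(P4)] Suppose $\xi$ has no zeros and $T$ is a period of $\om$. Then $F_\la(T)=\frac12\Delta+f\xi$, with $\Delta$ and $f$ holomorphic on $\C^\times$, and
\begin{equation}\label{per}
\Delta^2-4=4f^2\nu^2,\qquad \Delta(\Sp^1)\subset[-2,2],\qquad
\lim_{\la\to0}(\tfrac12\Delta+f\nu)e^{-T\nu}=1
\end{equation}
\cite[Proposition 5.5]{HKS1}. Conversely, \eqref{per} implies $F_\la(T)=\frac12\Delta+f\xi$ for \emph{all} $\xi\in I(a)$, because this loop is then the unitary factor of $\exp(T\xi)$.
\end{enumerate}

\begin{lemma}\label{m}
Let $m$ be the maximum of $\om$ on $I(a)$. Then the minimum is $-m$, the roots of $a$ lie in $e^{-2m}\le|\la|\le e^{2m}$, and $|\nabla\om|\le e^m$.
\end{lemma}

\begin{proof}
Exchanging the entries $\la\xi_{12}$ and $\xi_{21}$, and then adjusting phases, preserves $I(a)$ and reverses the sign of $\om(0)$.

Choose one root $\beta_j$ with $|\beta_j|\le1$ from each pair $\beta_j,1/\bar\beta_j$ of roots. The off-diagonal potential with $\la\xi_{12}$ proportional to $\prod(1-\bar\beta_j\la)$ has $e^{-2\om(0)}=\prod|\beta_j|$. This bounds the roots.

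Finally, $G=|\nabla\om|^2+\cosh2\om$ attains its maximum on $I(a)$. Suppose $\nabla\om\ne0$ there. Then $\nabla G=0$ forces the Hessian of $\om$ to have eigenvalues $-\sinh2\om$ and $\frac12\sinh2\om$. This gives $2G_{z\bar z}=\frac34\sinh^22\om+|\nabla\om|^2\cosh2\om>0$, which is impossible. So $G\le\cosh2m$.
\end{proof}

From now on $\tau<1$, except in one limit in the proof of Lemma \ref{flat}.

\begin{definition}
A \textbf{spectral datum} is a pair $D=(a,\Delta)$ which satisfies \eqref{per} for some $f$ and some $T\ne0$, together with the closing conditions
\[
f(1)=0,\qquad \Delta(\la_0)=\Delta(1)\cosh((1-ic)\rho)\quad\text{for some }\rho\ge0 .
\]
We call $\rho$ the \textbf{flux}. We write $K(D)$ for the compact set of pairs $(\xi,\ell)$, where $\xi\in I(a)$ and $\ell$ is an eigenline of $\xi(\la_0)$.
\end{definition}

The period $T$ is determined up to sign. Data of fixed degree converge when $a$ and $\pm T$ do. For $\psi_0\in\ell$ we have $\phi(z+T)=e^{\pm(1-ic)\rho}\phi(z)$. So each element of $K(D)$ defines a \textbf{cylinder} $X:\C/T\Z\to\Sp^3_\tau$. By \eqref{est},
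\begin{equation}\label{length}
\rho\le C\cdot\operatorname{length}X([0,T]).
\end{equation}
By (P3), the pairs belonging to one eigenvalue of $\xi(\la_0)$ form a connected set. The pairs belonging to the other eigenvalue give the same cylinders, reparameterized by $z\mapsto-z$.

A datum is \textbf{saturated} if $f/(\la-1)$ has no zeros on $\Sp^1$. Any datum can be saturated without changing its cylinders: replace $a$ by $P^2a$, where the real polynomial $P$ collects these zeros. We write $n_\pm(D)$ for the number of roots of $a$, with multiplicity, at which $\Delta=\pm2$.

\begin{lemma}\label{torusdata}
A torus as in Theorem \ref{sym} comes from a pair $(\xi,\ell)$ with the following property: every $T\in\Gamma\setminus\{0\}$ defines a datum $D=(a,\Delta_T)$ with $(\xi,\ell)\in K(D)$. Either $\xi$ has no zeros, or $a$ has a multiple root at $\la_0$.
\end{lemma}

\begin{proof}
Take $\xi$ without zeros. Since $F_1(T)=\pm1$, we have $f_T(1)=0$. Since $X$ and $d\log|\phi|$ are periodic, $\psi_0$ is an eigenvector of $F_{\la_0}(T)$, and its eigenvalue has the required form. If $\psi_0$ is not an eigenvector of $\xi(\la_0)$, then $f_T(\la_0)=0$ for all $T$. In that case we multiply $\xi$ by the real polynomial with roots $\la_0$ and $1/\bar\la_0$.
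\end{proof}

\subsection*{The Hopf cylinder.}
Take $\om=0$, $\gamma=1$ and $\psi_0=(1,w)$, and put $k(z)=\frac i4(z/w+w\bar z)$. In a suitable unitary basis, $\phi$ is a constant multiple of
\[
e^{-k(z)}\bigl((1+w)e^{i\Re z/2},\ (1-w)e^{-i\Re z/2}\bigr).
\]
So $X$ covers a Hopf torus. For $H>0$, and by continuity for $H=0$, the normal points into the solid torus around $\{z_2=0\}$. The meridian of this solid torus is given by $\Re T=2\pi$ and $\Im k(T)+c\Re k(T)=\pi$. Therefore
\begin{equation}\label{hopf}
T=2\pi\Bigl(1+\frac{2i\sin\vartheta}{r+r^{-1}+2\cos\vartheta}\Bigr),\qquad
\Delta(e^{2iu})=2\cos\Bigl(\frac{|T|}2\cos(u-\arg T)\Bigr).
\end{equation}
We have $2\pi<|T|\le2\sqrt2\,\pi$, and $\rho=|\Re k(T)|>0$ because $0<\arg T<\vartheta$. On $\Sp^1$, the function $\Delta-2$ has one double zero and $\Delta+2$ has two, one of them at $\la=1$. So the saturated datum has $n_+=n_-=2$. We call it the \textbf{Hopf datum}.

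\section{Alexandrov embedded cylinders}

\begin{definition}
A \textbf{filling} of a cylinder $X$ is a complete connected Riemannian $3$-manifold $N$ with boundary $\C/T\Z$, together with a local isometry $N\to\Sp^3_\tau$ extending $X$. We require that $n$ is the inner normal, and that $\partial N$ has an embedded normal collar of some constant width. A datum $D$ is \textbf{embedded} if all cylinders of $K(D)$ have fillings.
\end{definition}

Since $\mathrm{Ric}\ge2\tau^2$ and $H\ge0$, the distance to $\partial N$ is uniformly bounded on fillings. We write $d_N$ for the distance in $N$, $|x-y|$ for the flat distance in $\C/T\Z$, and $\nabla^2$ for the Laplacian of the induced metric.

\begin{lemma}\label{chord}
Let $S,S'\subset\Sp^3_\tau$ be surfaces with $H\ge0$. Suppose a geodesic leaves $x\in S$ at an angle $\varphi<\pi/2$ with $n(x)$, and reaches $y\in S'$ in the direction $-n(y)$. Then it extends to a family of paths, from the nearby points of $S$ to $S'$, whose length $u$ satisfies $\nabla^2\log u\le-\tau^2$ at $x$.

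For minimal surfaces in $\R^3$ with $\varphi=0$ and $\mathrm{II}(x)\ne0$, we can achieve $\nabla^2u<0$ at $x$.
\end{lemma}

\begin{proof}
Let $L$ be the length of the geodesic, and let $E_1,E_2$ be parallel orthonormal normal fields with $E_1(0)\in T_xS$. Use variation fields with normal parts $E_1$ and $(\cos\varphi+(1-\cos\varphi)t/L)E_2$. The boundary terms in the second variation formula sum to $-2H(x)\cos\varphi-2H(y)\le0$. So $|\nabla u|=\sin\varphi$ and $\nabla^2u\le(1-\cos\varphi)^2/L-\tau^2L$. The first claim follows from $1-\cos\varphi\le\sin\varphi$.

In $\R^3$, let $E_j$ be principal directions at $x$ with curvatures $k_j$, and use the fields $(1+\epsilon k_j(1-t/L))E_j$. Then $\nabla^2u=-2\epsilon(k_1^2+k_2^2)+O(\epsilon^2)$.
\end{proof}

By Lemma \ref{m} and \eqref{est}, for small $\delta$ the disc $|z-x|\le\delta e^{-m}$ is mapped to a graph of slope $O(\delta)$. The radius of this graph is comparable to $\delta e^{\om(x)-m}$.

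\begin{proposition}\label{thick}
There are constants $\delta,\theta\in(0,1)$ such that in every filling
\[
d_N(x,y)\ge\delta^2e^{-2m}e^{\theta(\om(x)+m)}\qquad\text{whenever }|x-y|\ge\delta e^{-m}.
\]
\end{proposition}

\begin{proof}
Let $u(x)$ be the minimum of $d_N(x,y)$ over these $y$. It is lower semicontinuous, and it has a positive lower bound because of the collar. By the sinh-Gordon equation and \eqref{est}, $-\nabla^2\om\le C$. Choose $\theta$ with $C\theta<\tau^2/2$. For small $\epsilon>0$, let $x$ minimize
\[
\log u-\theta\om+\epsilon\sqrt{1+(\Im(z/T))^2}.
\]
We claim that $u(x)\ge\delta^2e^{\om(x)-m}$. Since $\om\ge-m$, the claim gives $ue^{-\theta\om}\ge\delta^2e^{(\theta-2)m}$ at $x$, and the proposition follows as $\epsilon\to0$.

Suppose the claim fails, and take a path in $N$ realizing $u(x)$. Its end point $y$ satisfies $|x-y|>\delta e^{-m}$, because the boundary of the graph around $x$ is too far away. By the first variation at the minimum, the path leaves $x$ at an angle $O(\delta^2)$ with $n(x)$. It is therefore a geodesic until it next meets $\partial N$, and it cannot meet the graph again. So it next meets $\partial N$ at $y$, and does so orthogonally.

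The paths of Lemma \ref{chord} then stay in $N$. They give an upper barrier for $\log u$ with Laplacian at most $-\tau^2$. For small $\epsilon$ this contradicts the minimality of $x$.
\end{proof}

\subsection*{Limits.}
Consider a sequence of fillings $N_j$, with $\om(0)+m_j$ bounded. We multiply lengths by $e^{2m_j}$, and put $\zeta=e^{m_j}z$ and $\tilde\om=\om+m_j\ge0$. The boundaries then have uniformly bounded second fundamental forms. By Proposition \ref{thick} they have collars of uniform width. So a subsequence converges smoothly, with base point $0$, to a complete manifold $N_\infty$ with boundary.

If $m_j\to\infty$, then $N_\infty$ is flat and the terms of $\alpha_\la$ containing $\la$ disappear. The limit $s$ of $e^{m_j/2}(\bar\chi_1,\chi_2)$ then satisfies
\[
s_{\bar\zeta}=0,\qquad s_1s_2'-s_2s_1'=-\tfrac i4\gamma,\qquad |s|^2=e^{\tilde\om},\qquad|\nabla\tilde\om|\le1 .
\]
Thus $s''=ks$ for an entire function $k$. Cauchy's estimate gives $|s''|\le C|s|$, so
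\begin{equation}\label{ode}
s''=ks\quad\text{with $k$ constant.}
\end{equation}
By \eqref{spin}, $s$ is the Weierstrass spinor of the limiting minimal surface, up to a constant invertible matrix. In particular its second fundamental form vanishes nowhere.

\begin{lemma}\label{limit}
The boundary of $N_\infty$ is connected. Moreover, a cylinder has at most one filling.
\end{lemma}

\begin{proof}
Suppose $\partial N_\infty$ is disconnected. Then along a subsequence there are pairs of boundary points whose rescaled distance converges in $N_j$ and diverges in $\partial N_j$. By a diagonal argument, choose such pairs $(x_j,y_j)$ with the least possible limiting distance $L$. Proposition \ref{thick} shows that $L>0$ and that $\om(x_j)+m_j$ is bounded.

In the limit based at $x_j$, the number $L$ is the least distance between different boundary components, and it is attained at the base point. The shortest path is an interior geodesic, orthogonal to the boundary at both ends. This contradicts Lemma \ref{chord}.

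Now let $N,N'$ be fillings of one cylinder, and let $Z$ be the component of $N\times_{\Sp^3}N'$ containing the diagonal copy of the cylinder. Suppose $Z$ has other points lying over $\partial N$ or $\partial N'$. By the collars, these have positive distance from the diagonal copy. After translating and passing to a limit, this distance is attained. Lemma \ref{chord} again gives a contradiction. So $Z\to N$ and $Z\to N'$ are coverings with one sheet.
\end{proof}

Suppose $m$ is bounded. Then Lemma \ref{limit} shows that a limit of cylinders with fillings has a filling, and that fillings depend continuously on their cylinders. It also shows that for every $L$ there is a uniform constant $\Lambda$ with
\begin{equation}\label{arc}
d_N(x,y)\le L\ \Longrightarrow\ |x-y|\le\Lambda\qquad(x,y\in\partial N).
\end{equation}
A partition of unity therefore extends any linear coordinate of $\partial N$ to a smooth function on $N$. At each point, this function differs by a uniformly bounded amount from the value of the coordinate at any nearest boundary point.

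\begin{lemma}\label{glue}
Let $K$ be a compact translation invariant set of cylinders $(w,\xi,\ell,T)$ of fixed degree, all of which have fillings. If all translates of a cylinder $X$ are sufficiently close to $K$, then $X$ has a filling.
\end{lemma}

\begin{proof}
On the filling of each element of $K$, extend $y=\Im(z/T)$ as above, with $0$ as a regular value. Then $S=\{y=0\}$ is a compact separating surface. It lies at uniformly bounded distance from the base point, and its boundary is one circle of the cylinder. Fix a number $R$ that is large compared with these bounds.

For each $j\in\Z$ choose $X_j\in K$ close to the translate of $X$ by $ijRT$, and position it in $\Sp^3$ accordingly. Let $N_j\supset S_j$ be its filling. Then $X_{j+1}$ is close to the translate of $X_j$ that shifts $y$ by $R$. By continuity of fillings, the region $|y|\le R$ of $N_{j+1}$ is almost isometric to a region of $N_j$. This identification almost respects the boundary parameterizations and the maps to $\Sp^3$.

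The surface $S_j$ and the image of $S_{j+1}$ bound a compact block in $N_j$. Glue consecutive blocks by the identifications. The result is a manifold with boundary $\C/T\Z$. Patch the maps to $\Sp^3$ by a partition of unity, on overlaps of fixed width, and correct the result in the collar so that it restricts to $X$. All changes are uniformly $C^1$-small. So we obtain an immersion whose induced metric is complete and has a uniform collar.
\end{proof}

\begin{proposition}\label{clopen}
\begin{enumerate}
\item Embeddedness is an open condition on data of fixed degree, and a closed condition on those with $\rho>0$. This remains true when $w$ varies.
\item For an Alexandrov embedded torus, oriented by its inner normal, one of the data of Lemma \ref{torusdata} is embedded.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By (P3), $K(D)$ is upper semicontinuous in $D$, so Lemma \ref{glue} gives openness. If $\rho>0$, then $\xi(\la_0)$ has distinct eigenvalues and $K(D)$ is continuous in $D$. So Lemma \ref{limit} gives closedness.

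(2) Let $N$ be the compact manifold bounded by the torus. The map $\Gamma\to\pi_1(N)$ is onto \cite{Law}, and by duality its kernel has rank one. Let $T$ generate the kernel. The universal cover of $N$ is then a filling of $\C/T\Z$.

Let $D=(a,\Delta_T)$. By (P4), $\Gamma$ acts trivially on $K(D)$, so all translation orbits in $K(D)$ are compact and vary continuously. By Lemmas \ref{limit} and \ref{glue}, the elements with fillings form an open and closed subset of $K(D)$. Since $K(D)$ is connected up to $z\mapsto-z$, this subset is all of $K(D)$.
\end{proof}

\section{Compactness}

\begin{theorem}\label{compact}
Fix $w$ and $\rho_0>0$. The embedded data with $\rho\ge\rho_0$ have bounded degree and form a compact set.
\end{theorem}

\begin{proof}
\emph{Step 1: $m$ is bounded.} Suppose $m_j\to\infty$. Choose cylinders with $\om(0)=-m_j$, and form the flat limit $N_\infty$. If $|T_j|e^{m_j}$ had a bounded subsequence, \eqref{length} would give $\rho_j\to0$ along it. So by Lemma \ref{limit}, $\partial N_\infty$ is the plane $\C$. Let $Y:N_\infty\to\R^3$ be the limiting local isometry, and let $d$ be the distance to $\partial N_\infty$. Proposition \ref{thick} gives
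\begin{equation}\label{far}
d_{N_\infty}(x,x')\ge U(x):=\delta^2e^{\theta\tilde\om(x)}\qquad\text{for }|x-x'|\ge\delta .
\end{equation}
Hence for $l<U(x)/2$ the normal segment of length $l$ at $x$ exists, and $d\ge l/2$ at its end point $x+ln$.

If $k=0$ in \eqref{ode}, the boundary is Enneper's surface. Its normal has a limit at infinity, which we denote by both $n_+^\infty$ and $n_-^\infty$. If $k\ne0$, then with $\sigma=2\sqrt k\,\zeta$ we have
\[
Y=\Re(V_+e^{\sigma}+V_0\,\sigma+V_-e^{-\sigma})
\]
on the boundary, where $V_\pm\neq0$ are null vectors. In this case the normal tends to limits $n^\infty_\pm$ as $\Re\sigma\to\pm\infty$, and $Y$ changes by a translation under $\sigma\mapsto\sigma+2\pi i$.

In either case $U\to\infty$ in the ends. Moreover, arbitrarily far out in one end there are arcs whose end points satisfy
\[
|x-x'|\ge\delta,\qquad |Y(x)-Y(x')|\le C_0,
\]
with $C_0$ fixed. For Enneper's surface take double points, and otherwise take a fixed multiple of the period. We show that this contradicts \eqref{far}. Note that $d$ is at most the focal distance at any nearest boundary point.

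Suppose first that $n^\infty_+\ne-n^\infty_-$. Choose a unit vector $v$ with $\langle v,n^\infty_\pm\rangle>0$. For $d_0$ large, points with $d\ge d_0$ have all their nearest boundary points far out in the ends. So on $\{d\ge d_0\}$ the flow of the parallel field $v$ increases $d$ at a definite rate. It eventually carries any compact connected subset of $\{d\ge d_0\}$ into a Euclidean ball. Since the flow is injective, $Y$ is injective on each component of $\{d\ge d_0\}$.

Push a far arc inwards by the fixed distance $l=2(d_0+C_0+2)$. The resulting arc, and the balls of radius $C_0+2$ about its end points, lie in one such component. The images of these end points are at most $C_0+1$ apart. Therefore $d_{N_\infty}(x,x')\le2l+C_0+1$, contrary to \eqref{far}.

Suppose next that $n^\infty_+=-n^\infty_-$, and take this direction as vertical. Then $V_\pm$ are horizontal and $V_0$ is vertical. Consider a boundary point with $\cosh\Re\sigma=R$. Its distance to the axis is $O(R)$, the horizontal part of its normal is $O(1/R)$, and its focal distance is $O(R^2)$. Hence, at distance $\varrho$ from the axis, the horizontal derivatives of $d$ are $O(1/(1+\varrho))$.

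Push an arc in $\{\cosh\Re\sigma=R\}$ inwards by a distance $l\le U/3$ comparable to $R^\theta$. Start at one of its end points, move horizontally to the axis, and then move radially out to any distance $O(R)$. Along the way $d$ drops by only $O(\log R)$. So for large $R$, a solid cylinder about the axis, of height $l/4$ and containing the image of the pushed arc, lifts isometrically to $N_\infty$. The lift contains the pushed arc. Thus $d_{N_\infty}(x,x')\le2l+C_0$, again contrary to \eqref{far}.

\emph{Step 2: $|T|$ is bounded above and below.} The lower bound follows from \eqref{length} and Step 1. If $|T_j|\to\infty$, we obtain a limit $N_\infty$ with boundary $\C$. Its points lie at bounded distance from the boundary, and it satisfies \eqref{arc}. Extending both coordinates gives a smooth proper retraction $N_\infty\to\C$. The preimage of a regular value is a compact $1$-manifold with exactly one boundary point, which is absurd.

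\emph{Step 3.} By Steps 1 and 2, the functions $\Delta=\operatorname{tr}F_\la(T)$ form a normal family on $\C^\times$. No limit of $\Delta^2-4$ vanishes at $\la_0$, because $\rho\ge\rho_0$. The roots of $a$ are zeros of $\Delta^2-4$, and by Lemma \ref{m} they lie in a fixed compact annulus. So the degree is bounded, and every sequence of these data has a convergent subsequence. The limit is embedded by Proposition \ref{clopen}.
\end{proof}

\section{Deformation of spectral data}

\begin{lemma}\label{whitham}
Let $D$ be a saturated datum such that $a$ has a root of odd order. Then arbitrarily close to $D$ there are data of the same degree with larger flux.
\end{lemma}

\begin{proof}
Write $a=P^2a_0$, where $a_0$ has $2g_0\ge2$ simple roots, and write $\Delta=2\cosh h$. On the curve $\nu_0^2=a_0/\la$ we have $dh=b\,d\la/(\la^2\nu_0)$. The polynomial $b$ has $g_0+1$ roots in $\C^\times$, symmetric with respect to $\Sp^1$ \cite[Section 5]{HKS1}.

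We shall replace $h$ by a nearby function $h_t$ on small discs about some roots of $b$, symmetrically with respect to $\Sp^1$. Near the boundary circles, $h_t$ is the composition of $h$ with a conformal map close to the identity. We reglue the discs by these maps and uniformize the resulting sphere, keeping $0,1,\infty$ fixed. The new coordinate depends smoothly on $t$.

This produces a function $\Delta_t$ on $\C^\times$. With the choices below, $\Delta_t(\Sp^1)\subset[-2,2]$, $\Delta_t(1)=\Delta(1)$, and $\Delta_t^2-4$ still has $2g_0$ zeros of odd order. So $a_0$, $T$ and $Pf$ deform continuously, and \eqref{per} persists.

Since $D$ is saturated, $P$ also deforms, to a real divisor of the deformation of $Pf/(\la-1)$. Indeed, we take all zeros near $\Sp^1$, and choose the others symmetrically. It therefore suffices to arrange that the values $\Delta_t(\la_0)$ fill a neighbourhood of $\Delta(\la_0)$.

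Suppose first that $b$ has a root $\beta$ with $|\beta|<1$. In a local coordinate $x$ we have $h=h(\beta)+x^k$, with $k\in\{\frac32,2,\frac52,\dots\}$. If $k\notin\Z$, then $h(\beta)\in i\pi\Z$. For small $t\in\C$ put
\[
h_t=h(\beta)+(x-t)\Bigl(x+\frac t{k-1}\Bigr)^{k-1}.
\]
The gluing map is $x-t^2/(2(k-1)x)+O(t^3)$. So outside the discs the new coordinate is
\[
\la+\la(\la-1)\Bigl(\frac{\sigma}{\la-\beta}+\frac{\bar\sigma}{1-\bar\beta\la}\Bigr)+O(|t|^3),
\]
where $\sigma$ is a nonzero constant times $t^2$.

If $\beta\ne\la_0$, the bracket at $\la_0$ is an invertible $\R$-linear function of $\sigma$, because $|\la_0-\beta|<|1-\bar\beta\la_0|$. By a degree argument, the point with new coordinate $\la_0$ sweeps out a neighbourhood of $\la_0$. Since $\Delta$ is an open map, we are done.

If $\beta=\la_0$, that point has $x=O(|t|^2)$. Then $\Delta_t(\la_0)-\Delta(\la_0)$ is asymptotic to a nonzero multiple of a positive integer power of $t$. We are done again.

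Suppose now that all roots of $b$ lie on $\Sp^1$. None of them is then a root of $a_0$. Let $Q$ be a quadratic factor of $b$. Consider the functions $R=(\la-1)L/Q$, with $\deg L\le1$, which are imaginary on $\Sp^1$. They form a real plane, and $R\mapsto R(\la_0)$ maps it isomorphically onto $\C$.

On discs about the roots of $Q$, replace $h$ by $h+\la R\,dh/d\la$. If $\la=1$ lies in one of these discs, the value there is unchanged. The new coordinate is $\la+O(\|R\|^2)$ inside the discs and $\la-\la R+O(\|R\|^2)$ outside. We conclude as before.
\end{proof}

\begin{lemma}\label{flat}
A saturated embedded datum for which all roots of $a$ have even order is the Hopf datum.
\end{lemma}

\begin{proof}
The set $K(D)$ contains a cylinder with $\om=0$, which covers a Hopf torus. In its filling, consider the component of the preimage of the inner solid torus that is adjacent to the boundary. It covers that solid torus. So the meridian lies in $T\Z$, and $\pm T$ and $\Delta$ are given by \eqref{hopf}.

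It remains to exclude a root $\beta\notin\Sp^1$ of $a$. By (P2) we may discard all other roots and assume that $a$ has just the double roots $\beta$ and $1/\bar\beta$. The datum is still embedded. In \eqref{hopf}, the point $\beta=e^{2iu}$ solves $\frac12|T|\cos(u-\arg T)=\pi j$ for an integer $|j|\ge2$.

Let $r$ increase to $1$, with $\vartheta$ fixed. Since $|T|<4\pi$, the solution $\beta$ varies continuously and stays off $\Sp^1$. By Proposition \ref{clopen} the data remain embedded for $r<1$. Apply Lemma \ref{limit} to the off-diagonal potentials of Lemma \ref{m}, which have no zeros.

At $r=1$ we obtain a mean-convex Alexandrov embedded {\sc cmc} cylinder in the round sphere, of spectral genus two. By \cite[Theorem 1]{HKS3}, every such cylinder of finite type is rotational. This contradicts (P2).
\end{proof}

\begin{theorem}\label{classification}
Let $0<\tau<1$ and $H\ge0$. Every saturated embedded datum has $\deg a=4$, $n_+=n_-=2$ and $\Delta(1)=-2$. Those with $\rho>0$ form the connected component of the Hopf datum among all data with $\deg a=4$ and $\rho>0$. Those with $\rho=0$ lie in the closure of this component.
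\end{theorem}

\begin{proof}
Lemmas \ref{whitham} and \ref{flat} and Proposition \ref{clopen} give the following statement.
\begin{itemize}
\item[$(*)$] Every saturated embedded datum other than the Hopf datum is a limit of embedded data of the same degree with larger flux.
\end{itemize}
The numbers $n_\pm$ and $\Delta(1)$ are locally constant, and saturation is an open condition. So it suffices to treat data with $\rho>0$.

Given such a datum $D$, consider all embedded data with $\rho\ge\rho(D)$, $n_+\ge n_+(D)$ and $n_-\ge n_-(D)$. By Theorem \ref{compact}, one of them has maximal flux. We may take it to be saturated. By $(*)$ it is the Hopf datum. Hence $n_\pm\le2$ for every embedded datum.

Next, saturation is a closed condition on embedded data. Indeed, zeros of $f/(\la-1)$ approach $\Sp^1$ in symmetric pairs, so saturating an unsaturated limit would make $n_+$ or $n_-$ at least four.

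Take any nonempty open and closed subset of the saturated embedded data of a fixed degree with $\rho>0$. It contains a datum of maximal flux, and by $(*)$ this is the Hopf datum. So only $\deg a=4$ occurs, and these data form a connected set. Embedded data with $\deg a=4$ are automatically saturated. By Proposition \ref{clopen}, our connected set is therefore a whole component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Coverings of Hopf tori have spectral genus zero. For any other torus, apply Theorem \ref{classification} to the saturation of the datum from Proposition \ref{clopen}(2). Roots off $\Sp^1$ come in pairs $\beta,1/\bar\beta$ with the same value of $\Delta$. So they are simple, and there are at most four of them. In particular the potential in Lemma \ref{torusdata} has no zeros, and hence its polynomial $a$ has no roots on $\Sp^1$.
\end{proof}

\section{Spectral curves of minimal cylinders}

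From now on $H=0$. Then $w=ir$ and $c=0$, and the second closing condition reads $\Delta(\la_0)\le-2$. We use the coordinate $t=i(\la+1)/(\la-1)$, which maps $\Sp^1$ to $\R\cup\{\infty\}$. It sends
\[
1\mapsto\infty,\qquad \{0,\infty\}\mapsto\{\mp i\},\qquad\{\la_0,1/\la_0\}\mapsto\{\mp is\},\qquad s=\sqrt{1-\tau^2}.
\]
For a saturated embedded datum, let $e,\bar e$ be the roots of $a$ with $\Delta=-2$, and let $e',\bar e'$ be those with $\Delta=2$. Write
\begin{gather*}
e=x+iy,\qquad e'=-x'+iy',\qquad y,y'\ge0,\\
A=(t-e)(t-\bar e),\qquad B=(t-e')(t-\bar e'),\qquad C=t^2+1 .
\end{gather*}
We have $e,e'\neq i$ and $e'\notin\{e,is,\infty\}$. For the moment $e=\infty$ is allowed.

Suppose $x,x'>0$. Cut the plane along $[\bar e,e]$, $[i,e']$ and $[-i,\bar e']$. Let $g=\sqrt{C/B}$ with $g(\infty)=1$, choose $\sqrt A\sim-t$ at infinity, and put
\[
R=\frac g{\sqrt A},\qquad
\langle\varphi\rangle=\frac1\pi\int_0^\pi\varphi(x+iy\cos\theta)\,d\theta,\qquad
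\Psi(t)=\frac1{R(t)}\Bigl\langle\frac{g(z)}{z-t}\Bigr\rangle .
\]
Averages are taken in the variable $z$. Note that $\langle1/(z-t)\rangle=1/\sqrt A$. By Liouville's theorem, $\Psi$ is the only function bounded at $\infty$ with the following property:
\begin{equation}\label{RH}
R\Psi\text{ is holomorphic off }[\bar e,e],\qquad R(\Psi-1)\text{ is holomorphic near }[\bar e,e].
\end{equation}
The function $2\cos\pi\Psi$ is single valued, and it defines a datum if
\begin{equation}\label{close}
\Psi(\infty)=\langle g\rangle=1,\qquad\Re\Psi(is)=1 .
\end{equation}

\begin{proposition}\label{position}
A saturated embedded datum has $x'>0$. Either $e=is$, or else $0<x<\infty$, $\Delta=2\cos\pi\Psi$, the equations \eqref{close} hold, and
\begin{equation}\label{disc}
|e'|^2+2xx'\le1 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the set of saturated embedded data with $x,x'\in(0,\infty)$ which satisfy $\Delta=2\cos\pi\Psi$ and \eqref{close}. It contains the Hopf datum, for which
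\[
\Psi=\frac{t+\tau}{\sqrt C},\qquad e'=-\tau,\qquad e=\frac{1-\tau^2}{2\tau}.
\]
The set $\mathcal G$ is open. To see this, write $\Delta=2\cosh h$. Conditions \eqref{RH} and \eqref{close} for $h/i\pi$ prescribe its periods around the cuts, its values at the roots and at $\infty$, and its real part at $is$. For any datum these numbers are integers, and they vary continuously.

We claim that a limit of elements of $\mathcal G$ has $x'>0$, and that it either lies in $\mathcal G$ or has $e=is$. We exclude the other possibilities in turn.

\emph{The limits $x'=0$ and $e=\infty$.} Moving the contour from $[\bar e,e]$ to the other two cuts, we obtain on $\mathcal G$
\begin{equation}\label{legs}
\Im\int_i^{e'}R\,dz=0,\qquad
\Psi(t)-1=\pm\frac1{\pi iR(t)}\Bigl(\int_i^{e'}-\int_{-i}^{\bar e'}\Bigr)\frac{R(z)\,dz}{z-t}.
\end{equation}
For real $e'$ these are read as loop integrals around both cuts. They are unchanged when $A$ is scaled. So they persist in the limit, with $A\equiv1$ if $e=\infty$.

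If $e=\infty$, the first equation says that $g$ has no residue at $\infty$, that is, $x'=0$.

So suppose $x'=0$. On $[i,e']$ the form $R\,dz$ is $A(iu)^{-1/2}du$ times a real function of constant sign. Also $\Im A(iu)^{-1/2}$ does not change sign for $u>0$. The first equation therefore forces $A>0$ inside this segment. Hence either $e=\infty$, or $x=0$ and $y>1$. Now $R\,dz$ is a real measure $d\mu(u)$ of constant sign, and
\[
\Psi(is)-1=\pm\frac1{\pi R(is)}\int\frac{2u\,d\mu(u)}{u^2-s^2}.
\]
If $s<y'$, this is real and nonzero. If $s>y'$, then $R(is)$ is imaginary, and by Plemelj's formula the real part is $\pm1$. Both contradict \eqref{close}.

\emph{The limits $x=0$, $x'>0$, $y\ne s$.} The function $F=g/\sqrt{t^2+y^2}\sim1/t$ is holomorphic in the right half-plane. Cauchy's theorem gives $\int_\R\Re F(iu)\,du=\pi$. On the other hand $\pi\langle g\rangle=\int_{-y}^yF(iu)\,du$. So $\langle g\rangle=1$ means
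\begin{equation}\label{tail}
\int_y^\infty\Re F(iu)\,du=0 .
\end{equation}
For $u>0$ write $\sqrt{B(iu)}=b_1+ib_2$, with $b_1,b_2>0$. Then
\[
b_1b_2=x'u,\qquad b_1^2-b_2^2+u^2=|e'|^2,\qquad u^2=b_2^2\Bigl(1+\frac{y'^2}{b_2^2+x'^2}\Bigr).
\]
In particular $b_2$ increases with $u$.

If $y\ge1$, the integrand in \eqref{tail} is a positive multiple of $b_1$, which is impossible.

If $s<y<1$, then
\[
\Re\Psi(is)-1=\frac{\sqrt{y^2-s^2}}\pi\int_{-y}^y\frac{\Im(g(iu)/g(is))}{u-s}\,\frac{du}{\sqrt{y^2-u^2}} .
\]
This is nonzero, because $\arg g(iu)$ is strictly decreasing with values in $(-\frac\pi2,\frac\pi2)$.

If $y<s$, put $\sqrt{B(is)}=c_1+ic_2$. For $\Re t<0$ we have $\int_\R F(iu)\,du/(iu-t)=0$. Letting $t\to is$ gives
\[
\frac{\pi\tau\,(\Re\Psi(is)-1)}{2\sqrt{s^2-y^2}}=\int_y^\infty\frac{sc_1\Re F(iu)-uc_2\Im F(iu)}{u^2-s^2}\,du .
\]
Subtract $c_2/x'$ times \eqref{tail}. Here $F(iu)$ is a positive multiple of $-b_2-ib_1$ for $y<u<1$, and of $b_1-ib_2$ for $u>1$. By the relations above, the new integrand is a positive multiple of
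\[
\frac{b_2^2-c_2^2}{u^2-s^2}\quad(y<u<1),\qquad \frac{b_1^2+c_2^2}{u^2-s^2}\quad(u>1).
\]
Both are positive, so $\Re\Psi(is)>1$. This proves the claim.

Since $e=is$ forces $\rho=0$, Theorem \ref{classification} now gives all assertions except \eqref{disc}.

Suppose $y'\le1$, and put $x_*=(1-|e'|^2)/2x'\ge-x'/2$. On the line $\Re t=x_*$ we have $\Re C=\Re B$ and $|\Im C|\le|\Im B|$. By the maximum principle, $|g|<1$ to the right of this line. So $\langle g\rangle=1$ implies $x\le x_*$. This is \eqref{disc}, and it gives $y'<1$. Hence the condition $y'\le1$ is open and closed in $\mathcal G$. It holds at the Hopf datum, so by Theorem \ref{classification} it holds throughout.
\end{proof}

\section{Embedded minimal tori}

Consider an embedded minimal torus which is not congruent to $\mathcal C$. Its spectral genus is one or two. Each of its two sides gives a saturated embedded datum.

Passing to the other side replaces $z$ by $\bar z$. Up to a constant gauge, this replaces $\alpha_\la$ by $\overline{\alpha_{\bar\la}}$. So the branch points of the two spectral curves are \textbf{mirror images} under $t\mapsto-\bar t$.

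\subsection*{Spectral genus 2.}

\begin{proposition}\label{two}
If an embedded minimal torus has spectral genus two, then $\tau^2<1/3$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{position} to both sides. One branch point in the upper half-plane lies strictly to the left of the imaginary axis, and the other strictly to the right. So $x,x',y,y'>0$, and the second side is described by exchanging $(x,y)$ with $(x',y')$. Both sides satisfy \eqref{close} and \eqref{disc}. Let $\tilde\Psi$ be the function $\Psi$ of the second side.

Put $G(u)=(A(iu)B(iu))^{-1/2}$ with $G(0)>0$. For the second side, $G$ is replaced by $\bar G$. The boundary value of $R$ on the imaginary axis from the right is $\sigma G$, where
\[
\sigma(u)=\sqrt{1-u^2}\quad(|u|<1),\qquad\sigma(u)=i\operatorname{sgn}(u)\sqrt{u^2-1}\quad(|u|>1).
\]
By \eqref{RH}, Cauchy's formula gives
\[
\langle g\rangle=\frac12+\frac1{2\pi}\int_\R\Re(\sigma G)\,du,\qquad
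\Psi(is)=\frac12-\frac i{2\pi\tau G(s)}\,\mathrm{p.v.}\!\int_\R\frac{\sigma G\,du}{u-s}.
\]
Combining these with the same formulas for the second side, we get
\begin{gather}
\int_1^\infty\sqrt{u^2-1}\,\Im G\,du=0,\label{odd}\\
\Psi(is)+\overline{\tilde\Psi(is)}-1=\frac1{\pi\tau G(s)}\int_{|u|>1}\frac{\sqrt{u^2-1}\,G\,du}{|u-s|}.\label{even}
\end{gather}

We first locate the branch points. By symmetry assume $x\le x'$. For $u>0$, the sign of $\Im G$ is opposite to the sign of
\[
x'(|e|^2-u^2)-x(|e'|^2-u^2).
\]
This expression is nonincreasing in $u$. By \eqref{odd} it vanishes at some $u>1$, so it is nonnegative at $u=1$. Together with \eqref{disc} for the second side, this gives
\[
1-|e|^2\ge2xx'\ge2x^2,\qquad 1-|e'|^2\ge\frac{x'}x(1-|e|^2)\ge2x'^2 .
\]
Thus both $e$ and $e'$ lie in the ellipse $3(\Re t)^2+(\Im t)^2\le1$.

The left side of \eqref{even} has real part one. Also $|G(u)|^{-2}=|u^2+e^2|\,|u^2+e'^2|$. Take absolute values in \eqref{even}, substitute $v=u^2-1$ and apply the Cauchy--Schwarz inequality. We obtain
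\begin{equation}\label{JJ}
1\le J(1+e^2)\,J(1+e'^2),\qquad
J(M)=\frac{|M-\tau^2|}{\pi\tau}\int_0^\infty\frac{\sqrt v\,dv}{(v+\tau^2)\,|v+M|}.
\end{equation}
Let $M=1+e^2$ and $k=\Re M$. The ellipse condition says $4x^2\le k$. Hence $y^2\le1-\frac34k$, which gives $0<k\le\frac43$ and $(\Im M)^2\le k-\frac34k^2$. Since $\Im M\ne0$, we have $|v+M|>v+k$, and so
\[
J(M)<\frac{|M-\tau^2|}{\tau(\tau+\sqrt k)} .
\]
Finally,
\[
|M-\tau^2|^2-\tau^2(\tau+\sqrt k)^2\le(1-3\tau^2)k+\sqrt k\,\bigl(\tfrac14k^{3/2}-2\tau^3\bigr).
\]
If $\tau^2\ge1/3$, both terms on the right are nonpositive. Then $J(1+e^2)<1$, and likewise $J(1+e'^2)<1$. This contradicts \eqref{JJ}.
\end{proof}

\subsection*{Spectral genus 1.}

\begin{proposition}\label{one}
Up to congruence, the embedded minimal tori of spectral genus one are $\mathcal H$ and, exactly when $\tau^2<1/3$, one rotational torus.
\end{proposition}

\begin{proof}
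By (P3), a spectral curve of genus one determines the surface up to congruence. For each side, its branch point is either $e$ or $e'$.

If it is $e$ for both sides, then Proposition \ref{position} and the mirror symmetry give $e=is$. So there is at most one such torus.

Otherwise, let it be $e'=-x+iy$ for the first side, with $x,y>0$. For the second side it must then be $e=x+iy$. Let $A$ and $\langle\,\cdot\,\rangle$ refer to this point $e$. On the first side the remaining root is real, so $\Psi_1=1/g$. The condition $\Re\Psi_1(is)=1$ becomes
\begin{equation}\label{ellipse}
E(e):=\Re\sqrt{A(is)}=\tau,\qquad\text{that is,}\qquad x^2/\tau^2+y^2=1 .
\end{equation}
The level sets of $E$ are confocal ellipses, and $dE\ne0$ for $x>0$.

On the second side $B$ is a square. Partial fractions and $\langle g\rangle=1$ give
\[
\Psi_2=\frac{W-\sqrt A}{\sqrt C},\qquad W(t)=\sqrt{A(t)}\,\Bigl\langle\frac{\sqrt{C(z)}}{z-t}\Bigr\rangle .
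\]
So the remaining condition is $\Pi:=\tau^{-1}\Re W(is)=2$.

We show that $\Pi$ is strictly monotone on the arc \eqref{ellipse}. Put $V=\langle\sqrt C\rangle$, and let $V_e$ be its Wirtinger derivative with respect to $e$. Write the averages as contour integrals around $[\bar e,e]$ and differentiate. For a variation $\dot e$ we find
\[
\dot W=-\sqrt A\,\Bigl(\frac{V_e\dot e}{t-e}+\frac{\overline{V_e\dot e}}{t-\bar e}\Bigr),\qquad\text{hence}\qquad
\dot\Pi=\frac2\tau\,dE(V_e\dot e).
\]
Now $\Im(z/\sqrt{z^2+1})>0$ in the first quadrant. So $\partial V/\partial y<0$, and $V_e$ is not real. Thus $\dot\Pi\ne0$ for every nonzero $\dot e$ tangent to the arc.

At the end points $e=\tau$ and $e=i$, the function $\Pi$ has the limits $\sqrt{1+\tau^{-2}}$ and $1$. So $\Pi=2$ has no solution on the open arc if $\tau^2\ge1/3$, and exactly one if $\tau^2<1/3$.

This solution depends continuously on $\tau$, and it tends to the real point $1/\sqrt3$ as $\tau^2\to1/3$. The function $\Psi_1$ and the mirror image of $\Psi_2$ define two data with the same $a$, with periods $T_1$ and $T_2$. These periods are independent over $\R$, because $d\Psi_1$ is exact on the spectral curve and $d\Psi_2$ is not.

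We thus obtain a continuous family of minimal tori for $\tau^2\le1/3$. At $\tau^2=1/3$ the periods are the two meridians $2\pi(1\pm i\tau)$, and the torus is the embedded $\mathcal C$. By the maximum principle all tori of the family are embedded. Since $\Psi_1$ is single valued, translation by $uT_1$, for $u\in\R$, acts on $X$ by a unitary matrix with eigenvalues $1$ and $e^{\pm2\pi iu}$. So these tori are rotational.

Finally, $\mathcal H$ is invariant under $(z_1,z_2)\mapsto(e^{iu}z_1,e^{-iu}z_2)$ and is not a Hopf torus. So it has spectral genus one. Complex conjugation exchanges its two sides, so it is the torus with $e=is$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{B}, the spectral genus is at most two, and genus zero gives $\mathcal C$. A one-parameter group of symmetries acts by translations which preserve $\om$. By (P2) it forces the genus to be at most one. The theorem now follows from Propositions \ref{two} and \ref{one}.
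\end{proof}

\begin{remark}\label{sharp}
Spectral genus two does occur. Take $e'=-\bar e$. At $y=0$ the equations \eqref{close} read $\sqrt{1+x^2}=2x=2\tau$, with the nondegenerate solution $x=\tau=1/\sqrt3$. So they can be solved for $(x,\tau)$ when $y>0$ is small. Then $\Psi$ and its mirror image provide two periods close to the meridians of $\mathcal C$. The resulting minimal torus is close to $\mathcal C$, and is therefore embedded.
\end{remark}

\end{document}
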